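\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conjecture}{Conjecture}
\def\a{\alpha}
\def\l{\lambda}
\def\A{\mathfrak a}
\def\Ap{\overline{\mathfrak a}_+}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\e{{\rm e}}
\def\d{\,{\rm d}}
\def\B#1#2{\langle #1,#2\rangle}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\pf{\noindent{\bf Proof.} }
\def\QED{{\bf Q.E.D.}\par\vskip 5pt}
\date{}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Harish-Chandra's formula as a uniform estimate}

\bigskip
{\bf Abstract}
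\end{center}
The Harish-Chandra integral of a compact group acting on its Lie algebra is a finite sum over the Weyl group. For general real forms, starting with real symmetric matrices, no such formula is available. We prove that the formula survives as an estimate, uniformly in both arguments and for all complex values of the spectral parameter. We do the same for the spherical functions of every symmetric space of noncompact type, and for arbitrary positive multiplicities. For real parameters the estimates are two-sided, as conjectured by Graczyk and Sawyer. For imaginary parameters they give a stationary phase bound that is uniform through all degenerations.

\section{Introduction and setting}

Angular integrals in matrix models are governed by the formula of Harish-Chandra and Itzykson--Zuber \cite{HC,IZ},
\begin{equation}\label{hciz}
\int_{U(N)}\d U\,\e^{{\rm tr}(XUYU^\dagger)}
=C_N\sum_{\sigma\in S_N}\frac{\e^{\sum_i x_iy_{\sigma(i)}}}{\prod_{i<j}(x_i-x_j)(y_{\sigma(i)}-y_{\sigma(j)})}\ .
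\end{equation}
Following \cite{EP,PEDZ}, Bertola and Prats Ferrer \cite{BP} proved that for every compact semisimple group the correlation functions of this measure are again sums over the Weyl group. The analogous integrals for real symmetric and quaternionic matrices have been much studied \cite{BH,BE}, but in the real case only expansions are known. Even the order of magnitude is a difficult question, because the critical points of the exponent merge in many different ways when eigenvalues of $X$ and of $Y$ approach each other at different rates.

To state the question in general, let $\mathfrak g=\mathfrak k+\mathfrak p$ be a Cartan decomposition of a real semisimple Lie algebra, $K$ the compact group with Lie algebra $\mathfrak k$ acting on $\mathfrak p$, $\A\subset\mathfrak p$ a maximal abelian subspace and $\Ap$ a closed Weyl chamber. For $x\in\A$ and $\l\in\A_\C$ put
\[
I_\l(x)=\int_K\d U\,\e^{\B{x}{Ad_U\l}},
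\]
and let $\varphi_\l$ be Harish-Chandra's spherical function on the associated symmetric space, normalized so that the tempered functions have imaginary $\l$. We write $m_\a$ for the root multiplicities and $n_\a=(m_\a+m_{2\a})/2$. The sign $\asymp$ means that the ratio of the two sides lies between two positive constants.

\begin{conjecture}\label{one}
Let $x,\l\in\Ap$, and let products run over the positive indivisible roots.

{\rm(i)} Uniformly in $x$ and $\l$,
\begin{align*}
I_\l(x)&\asymp\e^{\B x\l}\prod_\a\big(1+\a(x)\a(\l)\big)^{-n_\a},\\
\varphi_\l(\exp x)&\asymp\e^{\B x{\l-\rho}}\prod_\a\Big(1+\frac{\a(x)}{1+\a(x)\a(\l)}\Big)\big(1+\a(\l)\min(\a(x),1)\big)^{-n_\a}.
\end{align*}

{\rm(ii)} Uniformly in $x$ and $\l$,
\[
|I_{i\l}(x)|\le C\sum_{w\in W}\prod_\a\big(1+|\a(x)\a(w\l)|\big)^{-n_\a},
\]
and the same bound holds for $\varphi_{i\l}(\exp x)$ when $x$ stays in a bounded set.
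\end{conjecture}

Part (i) is, in an equivalent form, due to Graczyk and Sawyer, who proved it in type $A$ and in rank one \cite{GS1,GS2}. For fixed $\l$ the estimate of $\varphi_\l$ was known before \cite{Anker,Schapira,NPP}. Part (ii) is what stationary phase predicts. Duistermaat, Kolk and Varadarajan \cite{DKV} proved it when $x$ stays in a compact subset of an open face of the chamber. Marshall \cite{Marshall} proved it when the direction of $\l$ stays away from the walls, and Langen \cite{Langen} treated Dunkl kernels with one regular argument. Estimates uniform in both variables are known for complex groups \cite{CN} and for $SL(3,\R)$ \cite{Li}. For general groups there is the weaker bound $(1+|x||\l|)^{-1/2}$ \cite{BlP}. For large $x$, a Weyl sum majorant with a polynomial loss in $\l$ appears in \cite{BMMP}. To our knowledge both parts were open in general.

We prove Conjecture \ref{one} as a special case of Thm.~\ref{main}, which allows every complex $\l$, unbounded $x$ and arbitrary multiplicities. For example, for real diagonal $X$ and complex diagonal $Y$ it gives the counterpart of (\ref{hciz}),
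\[
\Big|\int_{O(N)}\d O\,\e^{{\rm tr}(XOYO^{T})}\Big|\le C_N\sum_{\sigma\in S_N}\frac{\big|\e^{\sum_ix_iy_{\sigma(i)}}\big|}{\prod_{i<j}\big(1+|x_i-x_j|\,|y_{\sigma(i)}-y_{\sigma(j)}|\big)^{1/2}}\ .
\]
The corresponding bound for correlation functions is Corollary \ref{corr}.

The proof does not analyze critical points. We move $x$ to infinity along the edge of the chamber in which it is largest. At infinity the function becomes that of a root system of smaller rank, and we show that it changes only by a matrix close to the identity along the way (Thm.~\ref{descent}). The descent goes back to Harish-Chandra's constant term. The study of the Dunkl kernel along regular rays by asymptotic integration is due to de Jeu and R\"osler \cite{dJR}, and the energy identity used in Section \ref{proof} comes from \cite{dJ93}. The new point is the uniformity of the descent.

\medskip
We now fix the notation. Let $R$ be a root system in a Euclidean space $\A$, not necessarily spanning it, with Weyl group $W$, positive roots $R_+$ and a $W$--invariant multiplicity $k$. We identify $\A$ with its dual and extend $\B\cdot\cdot$ bilinearly. We treat two cases together.
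\begin{itemize}
\item In the {\bf flat} case $R$ is reduced, possibly not crystallographic, $k\ge0$, $\chi(s)=1/s$ and $\rho=0$.
\item In the {\bf curved} case $R$ is crystallographic, possibly not reduced, $k>0$, $\chi(s)=1/(\e^s-1)$ and $\rho=\frac12\sum_{\a>0}k_\a\a$.
\end{itemize}
Let $R_+^0$ be the set of positive indivisible roots. For $\a\in R^0_+$ put $n_\a=k_\a+k_{2\a}$, $\kappa_\a=k_\a+2k_{2\a}$ and $\nu_\a(\l)=2\a(\l)/|\a|^2$, with $k_{2\a}=0$ if $2\a\notin R$. The operators
\begin{equation}\label{T}
T_\eta=\partial_\eta+\sum_{\a\in R_+}k_\a\,\a(\eta)\,\chi(\a(x))\,(1-s_\a)+\rho(\eta),\qquad\eta\in\A,
\end{equation}
are those of Dunkl in the flat case, and those of Cherednik (for the opposite positive system) in the curved case. We use the following published facts.

\begin{itemize}
\item[\bf(A)] \cite{dJ93,Op93,Op95} The solutions of $T_\eta f=\B\eta\l f$ ($\eta\in\A$) that are analytic near $0$ are the multiples of one function $G_\l$, with $G_\l(0)=1$. It is holomorphic in $(x,\l)$, for $\l\in\A_\C$ and $x$ in a tube around $\A$. For real $x$ one has $|G_\l(x)|\le|W|^{1/2}\e^{|x||\re\l|}$. The average $F_\l(x)=|W|^{-1}\sum_wG_\l(wx)$ is $W$--invariant in $\l$. For real $x$ and $\l$ one has $G_\l(x)>0$ \cite{Rosler,Schapira}.

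\item[\bf(B)] \cite{dJ93} In the flat case $E(x,\l)=G_\l(x)$ is entire, $E(x,\l)=E(\l,x)$ and $E(wx,w\l)=E(x,\l)$.

\item[\bf(C)] \cite{HS} In the curved case, for generic $\l$ and $x$ in the open chamber, $F_\l=\sum_wc(w\l)\Phi_{w\l}$. Here $\Phi_\l=\e^{\l-\rho}\sum_{\gamma}\Gamma_\gamma(\l)\e^{-\gamma}$ is Harish-Chandra's convergent series, indexed by sums $\gamma$ of positive roots, and $c(\l)$ is a positive constant times
\begin{equation}\label{c}
\prod_{\a\in R^0_+}\frac{\Gamma(\frac{\nu_\a}2)\,\Gamma(\frac{\nu_\a+1}2)}{\Gamma(\frac{\nu_\a+\kappa_\a}2)\,\Gamma(\frac{\nu_\a+k_\a+1}2)}\ .
\end{equation}

\item[\bf(D)] \cite{RKV} In the curved case $F_{\l+\mu}(x)\le\e^{\B x\mu}F_\l(x)$ for $x,\l,\mu\in\Ap$.

\item[\bf(E)] \cite{dJ06,HS} $I_\l$ is the flat $F_\l$ for the indivisible restricted roots with $k_\a=(m_\a+m_{2\a})/2$. The function $\varphi_\l\circ\exp$ is the curved $F_\l$ for the doubled restricted roots with $k_{2\a}=m_\a/2$.
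\end{itemize}

For $x\in\Ap$ and $\l\in\A_\C$ we define, in the flat case,
\[
m(x,\l)=m_0(x,\l)=\e^{\re\B x\l}\prod_{\a\in R^0_+}\big(1+\a(x)|\a(\l)|\big)^{-n_\a},
\]
and in the curved case
\begin{align*}
m_0(x,\l)&=\e^{\re\B x\l-\rho(x)}\prod_{\a\in R^0_+}\big(1+|\a(\l)|\min(\a(x),1)\big)^{-n_\a},\\
m(x,\l)&=m_0(x,\l)\prod_{\a\in R^0_+}\Big(1+\frac{\a(x)}{1+\a(x)|\a(\l)|}\Big).
\end{align*}
Finally $M(x,\l)=\sum_wm(x,w\l)$ and $M_0(x,\l)=\sum_wm_0(x,w\l)\le M(x,\l)$. Unless we say otherwise, the constants $c,C>0$ and those implied by $\lesssim$ and $\asymp$ depend only on $R$ and $k$.

\section{Parabolic decompositions}

All our estimates are proved by induction on the rank of $R$. The components of $x$ and $\l$ orthogonal to $R$ contribute the same exponential to $G$, $F$ and $m$, and the case $x=0$ is trivial. In the inductive step we may therefore assume that $R$ spans $\A$ and that $0\ne x\in\Ap$.

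Among the simple roots $\a_i$ choose $\a_j$ with $r:=\a_j(x)$ maximal. Define $\xi$ by $\a_i(\xi)=\delta_{ij}$, and write
\[
x=y+r\xi,\quad y\in\Ap,\qquad R'=\{\a\in R:\a(\xi)=0\},\qquad R''=R_+\setminus R'.
\]
A prime marks objects attached to the root system $R'$ in the same space $\A$. The group $W'$ is the stabilizer of $\xi$, and it permutes $R''$. We have
\[
\a(x)\asymp r\asymp|x|\quad(\a\in R''),\qquad G'_\l(y+t\xi)=\e^{t\B\xi\l}G'_\l(y).
\]
If $\l$ is real and strictly dominant and $w\notin W'$, then
\begin{equation}\label{neg}
\a(w\l)<0\quad\hbox{for some }\a\in R''.
\end{equation}
Otherwise the $R'$--dominant element of $W'w\l$ would be dominant, hence equal to $\l$.

Let $\mathcal L$ be the finite set of nonzero linear forms consisting of the roots and of the maps $\l\mapsto\B\xi{v\l-w\l}$ with $W'v\ne W'w$. Fix a dominant $\eta_0\in\A$ with $|\ell(\eta_0)|\ge1$ for all $\ell\in\mathcal L$.

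Let $h(\l)$ be the quotient $m/m'$ with the factor $\e^{-(\rho-\rho')(x)}$ left as it is, and with $\a(x)$ replaced by $r$ in the remaining factors. Define $h_0$ from $m_0/m_0'$ in the same way. Both are $W'$--invariant functions of $\l$, and
\begin{equation}\label{factor}
m(x,\l)\asymp h(\l)\,m'(x,\l),\qquad m_0(x,\l)\asymp h_0(\l)\,m_0'(x,\l).
\end{equation}

\begin{lemma}\label{weights}
{\rm(i)} $m(x,\l+\mu)\lesssim\e^{Cr|\mu|}m(x,\l)$ for all $\l,\mu\in\A_\C$.

{\rm(ii)} If $\a\in R''$ and $\re\a(\l)\le-|\a(\l)|/3$, then $m(x,\l)\lesssim\e^{-cr|\a(\l)|}M(x,\l)$.

{\rm(iii)} If $\l\in\Ap$, then $M(x,\l)\asymp m(x,\l)$.

\noindent Parts {\rm(i)} and {\rm(ii)} also hold for $m_0$ and $M_0$.
\end{lemma}
\pf Replacing $\l$ by $\l+\mu$ changes the non-exponential factors by at most $C(1+r|\mu|)^C$. This gives (i). For (ii) take $\mu=s_\a\l-\l$. Then $|\mu|\lesssim|\a(\l)|$ and $\re\B x\mu\gtrsim r|\a(\l)|$, so the exponential gain in $m(x,s_\a\l)$ beats the polynomial loss.

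For (iii) we may, by (i), replace $\l$ by $\l+A\eta_0/r$ with a large constant $A$. By (\ref{neg}) and (ii), the terms of $M$ with $w\notin W'$ then add up to at most $M/2$. The remaining terms add up to $\asymp hM'$, and $hM'\asymp hm'\asymp m$ by induction on the rank. \QED

Next we describe the action of the reflections. In the flat case $G_\l(s_\a x)=G_{s_\a\l}(x)$. In the curved case, for a simple root $\a$, a direct computation from (\ref{T}) gives $T_\eta s_\a=s_\a T_{s_\a\eta}+\kappa_\a\a(\eta)$. Hence $s_\a G_\l-(\kappa_\a/\nu_\a)G_\l$ is an eigenfunction with eigenvalue $s_\a\l$, and by (A)
\begin{equation}\label{intertw}
s_\a G_\l=G_{s_\a\l}+\frac{\kappa_\a}{\nu_\a(\l)}\,(G_\l-G_{s_\a\l}).
\end{equation}
Suppose that $|\a(\l)|\ge\Delta>0$ for all roots. Iterating (\ref{intertw}), we find for every root $\a$ a matrix $S_\a$, rational in $\l$, such that
\begin{equation}\label{S}
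G_{w\l}(s_\a x)=\sum_{v\in W}(S_\a)_{wv}\,G_{v\l}(x),\qquad S_\a=P_\a+O\big(\Delta^{-1}+\Delta^{-|R_+|}\big).
\end{equation}
Here $P_\a$ is the matrix of the permutation $w\mapsto s_\a w$. In the flat case $S_\a=P_\a$. In the curved case we also get
\begin{equation}\label{sym}
\sum_{w\in W}G_\l(wx)=\sum_{w\in W}\pi(w\l)\,G_{w\l}(x),\qquad\pi(\l)=\prod_{\a\in R_+^0}\Big(1+\frac{\kappa_\a}{\nu_\a(\l)}\Big).
\end{equation}
Indeed, if $w_0$ is the longest element, only the term $w=w_0$ on the left contributes to the coefficient of $G_{w_0\l}$, and it gives $\pi(w_0\l)$. The other coefficients follow from the $W$--invariance of $F_\l$ in $\l$ and the linear independence of the $G_{w\l}$. Formula (\ref{sym}) remains true for the functions $G$ if $W,\pi$ are replaced by $W',\pi'$, because the coefficients in (\ref{intertw}) are the same for $G$ and $G'$. We write $\pi''=\pi/\pi'$ and $c''=c/c'$. These functions are $W'$--invariant.

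Put $\delta(x)=\prod_{\a\in R''}\a(x)^{k_\a}$ in the flat case and $\delta(x)=\prod_{\a\in R''}(2\sinh\frac{\a(x)}2)^{k_\a}$ in the curved case. This function is $W'$--invariant, and the eigenvalue equation can be written as
\begin{equation}\label{split}
(T'_\eta-\B\eta\l)(\delta G_\l)(x)=\sum_{\a\in R''}k_\a\a(\eta)\chi(\a(x))\,\delta(x)G_\l(s_\a x).
\end{equation}
Since $T'_\xi=\partial_\xi$, the vector $u_w(t)=(\delta G_{w\l})(y+t\xi)$, $w\in W$, satisfies
\begin{equation}\label{ode}
\frac{\d u}{\d t}=(D+B(t))\,u,\qquad B(t)=\sum_{\a\in R''}k_\a\a(\xi)\,\chi(\a(y+t\xi))\,S_\a .
\end{equation}
Here $D$ is diagonal with entries $d_w=\B\xi{w\l}$, which are constant on the cosets $W'w$.

\section{Asymptotic integration}

For a matrix $X$ indexed by $W$, let $X^0$ be the part whose row and column lie in the same coset $W'w$, and let $X^1=X-X^0$. Suppose that
\[
\|B(t)\|\le\beta(\re t),\qquad\|B^0(t)\|\le\beta_0(\re t),
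\]
where $\beta$ decreases to zero. Given $\Delta>0$, put
\[
\varepsilon(\tau)=\frac{\beta(\tau)}\Delta+\int_\tau^\infty\Big(\beta_0+\frac{\beta^2}\Delta\Big).
\]

We first estimate this quantity for (\ref{ode}). Let $\Delta=L/r$ with $L\ge1$, and assume $|\a(\l)|\ge\Delta$ for all roots. The matrix $B$ is holomorphic for $\re t>0$, and $P_\a^0=0$ for $\a\in R''$. In the flat case we can take $\beta=C/\tau$ and $\beta_0=0$. In the curved case we can take $\beta=C(1+\sigma)/(\e^\tau-1)$ and $\beta_0=C\sigma/(\e^\tau-1)$, where $\sigma=r(1+r)^{|R_+|}/L$. Since $\int_r^\infty(\e^\tau-1)^{-i}\d\tau\le(\e^r-1)^{-1}$ for $i=1,2$, we obtain
\begin{equation}\label{eps}
\varepsilon(r)\lesssim\frac1L\quad\hbox{(flat case)},\qquad\varepsilon(r)\lesssim\frac{\e^{-r/2}}L\quad\hbox{(curved case)}.
\end{equation}

The next two lemmas are quantitative forms of Levinson's theorem \cite{Lev}. In both we assume $\varepsilon(r)\le\varepsilon_0$, where $\varepsilon_0$ is small and depends only on $|W|$.

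\begin{lemma}\label{real}
Assume $\re(d_1-d_w)\ge\Delta$ for $w\notin W'$, and let $u$ solve (\ref{ode}) on $[r,\infty)$. Split $V=\e^{-td_1}u$ as $(p,q)$, where $p$ collects the components in $W'$. Then $q\to0$, $p$ converges, and
\[
|p(\infty)-p(\tau)|\lesssim\varepsilon(\tau)^{1/2}|V(r)|\qquad(\tau\ge r).
\]
The convergence is uniform when $\Delta,\beta,\beta_0$ and a bound for $|V(r)|$ are fixed.
\end{lemma}
\pf Since $\beta\le\Delta/4$,
\[
\frac{\d}{\d t}|V|^2\le-2\Delta|q|^2+2\beta_0|p|^2+4\beta|p||q|+2\beta|q|^2
\le-\Delta|q|^2+\Big(2\beta_0+\frac{8\beta^2}\Delta\Big)|V|^2 .
\]
Hence $\sup|V|^2+\Delta\int|q|^2\lesssim|V(r)|^2$. Integrating $|\d p/\d t|\le\beta_0|p|+\beta|q|$ and using the Cauchy--Schwarz inequality gives the claim on $p$. Finally $\d q/\d t=(D-d_1)q+O(\beta|V|)$, so $q\to0$. \QED

\begin{lemma}\label{imag}
Assume that $B$ is holomorphic on $\re t\ge r$ and that $|\im(d_v-d_w)|\ge\Delta$ whenever $W'v\ne W'w$. Then (\ref{ode}) has a fundamental matrix $(\mathbf 1+Z(t))\e^{tD}$ with $\|Z(t)\|\lesssim\varepsilon(\re t)$. If $D$ and $B$ depend holomorphically on a parameter in a connected set on which these bounds hold, then so does $Z$.
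\end{lemma}
\pf We must solve $\d Z/\d t=[D,Z]+B(\mathbf 1+Z)$. We work with bounded continuous matrix functions on $\re t\ge r$ that are holomorphic in the interior. Define $Z\mapsto\widehat Z$ by
\begin{align*}
\widehat Z^1_{vw}(t)&=\mp i\int_0^\infty\e^{\mp is(d_v-d_w)}\big(B(\mathbf 1+Z)\big)_{vw}(t\pm is)\d s,\\
\widehat Z^0(t)&=-\int_0^\infty\Big(B^0(\mathbf 1+Z^0)+(B^1\widehat Z^1)^0\Big)(t+s)\d s .
\end{align*}
In the first line the sign is chosen so that $\pm\im(d_v-d_w)<0$, and the exponential then has modulus at most $\e^{-\Delta s}$. Thus $\|\widehat Z^1(t)\|\lesssim(1+\sup\|Z\|)\beta(\re t)/\Delta$, and consequently
\[
\|\widehat Z(t)\|\lesssim(1+\sup\|Z\|)\,\varepsilon(\re t).
\]
The map is affine, and its linear part has norm $O(\varepsilon(r))$, so it is a contraction. Differentiating the two integrals shows that its fixed point solves the equation. The signs are constant on a connected parameter set and the iteration converges uniformly, which gives the holomorphic dependence. \QED

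\section{The descent formula}

We first compute the limit at infinity in the range where one coset dominates.

\begin{proposition}\label{limit}
Let $\re\l$ be strictly dominant. Then
\[
\lim_{t\to+\infty}\e^{-t\B\xi\l}(\delta G_{w\l})(y+t\xi)=
\begin{cases}b(\l)\,G'_{w\l}(y),&w\in W',\\0,&w\notin W'.\end{cases}
\]
In the flat case $b(\l)=b_0\prod_{\a\in R''}\a(\l)^{-k_\a}$, with principal branches and a constant $b_0$. In the curved case $b=\frac{|W|}{|W'|}\,c''/\pi''$.
\end{proposition}
\pf In this proof $y$ varies over the tube in (A). Let $y$ and $\l$ stay in compact sets, and start (\ref{ode}) at a large time, so that Lemma \ref{real} applies. The limits exist locally uniformly, hence are holomorphic, and they vanish for $w\notin W'$.

Write (\ref{split}) for $w\l$, $w\in W'$, at the point $y+t\xi$, and multiply by $\e^{-t\B\xi\l}$. The right-hand side tends to zero, by (\ref{S}) and because $\chi\to0$. So the limit is an eigenfunction of the $T'_\eta$, and by (A) it equals $b_w(\l)G'_{w\l}(y)$ for some number $b_w(\l)$.

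In the flat case take $y=0$. We have $E(t\xi,w\l)=E(t\xi,\l)$ for $w\in W'$, so $b_w=b$ does not depend on $w$. The eigenvalue equation in the variable $\l$ reads
\[
\partial_\eta\big(\e^{-t\B\xi\l}E(t\xi,\l)\big)=-\e^{-t\B\xi\l}\sum_{\a\in R''}k_\a\frac{\a(\eta)}{\a(\l)}\big(E(t\xi,\l)-E(t\xi,s_\a\l)\big).
\]
Multiplying by $\delta(t\xi)$ and passing to the limit gives $\partial_\eta b=-b\sum_{R''}k_\a\a(\eta)/\a(\l)$, as claimed.

In the curved case take $\l$ generic and $y$ real and strictly dominant for $R'$. In the series $\Phi_{w\l}$, $w\in W'$, only the terms with $\gamma(\xi)=0$ survive in the limit. Their coefficients obey the recursion defining $\Phi'_{w\l}$. By (C), therefore,
\[
\lim_{t\to\infty}\e^{-t\B\xi\l}(\delta F_\l)(y+t\xi)=\sum_{w\in W'}c(w\l)\Phi'_{w\l}(y)=c''(\l)F'_\l(y).
\]
Expand $F_\l$ and $F'_\l$ by (\ref{sym}) and compare the coefficients of the independent functions $G'_{w\l}$. This gives $b_w=\frac{|W|}{|W'|}c''/\pi''$, and continuity removes the genericity assumption. \QED

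Fix $L\ge1$ so large that (\ref{eps}) makes Lemma \ref{imag} applicable with $\|Z(r)\|\le1/2$. We call $\l$ {\bf separated} if
\[
|\im\ell(\l)|>L/r\qquad\hbox{for all }\ell\in\mathcal L .
\]
No condition is imposed on $\re\l$. The set of separated points is $W$--invariant and its components are convex. On each component the explicit expressions for $b(w\l)$ are holomorphic, since their singularities occur at real values of the roots.

\begin{theorem}[Descent formula]\label{descent}
For separated $\l$ there is a matrix $Z$ with $\|Z\|\le\frac12$ such that
\begin{equation}\label{desc}
\delta(x)\,G_{w\l}(x)=\sum_{v\in W}(\mathbf 1+Z)_{wv}\;b(v\l)\,G'_{v\l}(x),\qquad w\in W.
\end{equation}
In the flat case $b_0\neq0$. In the curved case $\|Z\|\lesssim\e^{-r/2}$, and
\begin{equation}\label{descF}
\delta(x)F_\l(x)=\sum_{v\in W'\backslash W}c''(v\l)F'_{v\l}(x)+O\Big(\e^{-r/4}\sum_{v\in W}\big|b(v\l)G'_{v\l}(x)\big|\Big).
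\end{equation}
\end{theorem}
\pf Let $\mathcal U$ be a component of the separated set. By Lemma \ref{imag},
\[
u(t)=(\mathbf 1+Z(t))\,\e^{tD}a(\l),
\]
where the vector $a(\l)$ is independent of $t$ and holomorphic on $\mathcal U$. Fix $v\in W$. The points of $\mathcal U$ at which $\re v\l$ is strictly dominant form a nonempty open set. There $\re d_w\le\re d_v$ for all $w$, and $Z(t)\to0$. Proposition \ref{limit}, applied to $v\l$, gives
\[
a_v(\l)=\lim_{t\to\infty}\e^{-td_v}u_v(t)=b(v\l)\,G'_{v\l}(y).
\]
By analytic continuation the two ends of this identity agree on all of $\mathcal U$. Setting $t=r$ gives (\ref{desc}).

If $b_0$ were zero, $E(x,\cdot)$ would vanish on $\mathcal U$ and hence identically, contradicting $E(x,0)=1$. For (\ref{descF}), multiply (\ref{desc}) by $\pi(w\l)/|W|$, which is $O((1+r)^C)$, and sum over $w$, using (\ref{sym}) for $R$ and for $R'$. \QED

It remains to estimate the coefficients. Assume that $|\a(\l)|\ge1/r$ for $\a\in R''$. In the flat case it is clear that
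\begin{equation}\label{bflat}
|b(\l)|/\delta(x)\asymp h(\l).
\end{equation}
In the curved case (\ref{c}) shows that $b$ is a positive constant times the product, over $\a\in R''\cap R_+^0$, of
\[
\frac{\Gamma(\frac\nu2+1)\,\Gamma(\frac{\nu+1}2)}{\Gamma(\frac{\nu+\kappa_\a}2+1)\,\Gamma(\frac{\nu+k_\a+1}2)}\ ,\qquad\nu=\nu_\a(\l).
\]
By the Stirling and reflection formulas this factor is $O((1+|\nu|)^{-n_\a})$, except in the half-strip $\re\nu<-\frac12$, $|\im\nu|<1$, where the bound has an extra factor $1/|\im\nu|$. For $\nu\ge0$ the factor is $\asymp(1+\nu)^{-n_\a}$.

Call $\l$ {\bf exceptional} if $\nu_\a(\l)$ lies in this half-strip for some $\a\in R''\cap R^0_+$. This property is $W'$--invariant. We have $\delta(x)\asymp\e^{(\rho-\rho')(x)}\prod\min(r,1)^{n_\a}$, the product being over $R''\cap R^0_+$. Also $1/|\nu|\asymp r/(1+r|\nu|)$ under our assumption. So for non-exceptional $\l$,
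\begin{equation}\label{bcurved}
|b(\l)|/\delta(x)\lesssim h_0(\l),\qquad|c''(\l)|/\delta(x)\lesssim h(\l),
\end{equation}
and both bounds are two-sided if $\l$ is real and dominant. For separated exceptional $\l$ they hold with an extra factor $(1+r)^C$. That factor is harmless, since by Lemma \ref{weights}(ii)
\begin{equation}\label{exc}
(1+r)^Cm(x,\l)\lesssim\e^{-cr}M(x,\l)\qquad\hbox{for exceptional }\l,
\end{equation}
and likewise for $m_0$ and $M_0$.

\section{Proof of Conjecture \ref{one}}\label{proof}

By (E), Conjecture \ref{one} is contained in parts (a) and (c) of the following theorem.

\begin{theorem}\label{main}
In the flat and in the curved case, the following estimates hold for all $x\in\Ap$ and $\l\in\A_\C$, with constants depending only on $R$ and $k$.

{\rm(a)} $\displaystyle\sum_{w\in W}|G_{w\l}(x)|\lesssim M_0(x,\l)$ and $|F_\l(x)|\lesssim M(x,\l)$.

{\rm(b)} In the flat case, $\displaystyle\sum_{w\in W}|E(x,w\l)|\asymp M(x,\l)$.

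{\rm(c)} If $\l\in\Ap$, then $F_\l(x)\asymp m(x,\l)$.
\end{theorem}

\begin{remark}
For non-real $\l$ the function $F_\l$ can vanish, so it has no pointwise lower bound. In the flat case $F_\l(x)$ is the mean of the $|W|$ numbers $E(x,w\l)$, and part (b) gives the size of the largest of them for every complex $\l$.
\end{remark}

\begin{remark}
We make no claim about the dependence of the constants on the rank. Spherical functions of compact symmetric spaces, which correspond to imaginary $x$ in the curved case, are not covered.
\end{remark}

\pf For empty $R$ there is nothing to prove. Assume the theorem for $R'$.

\medskip\noindent{\it Part (a) for separated $\l$.} In the flat case, combine (\ref{desc}) and (\ref{bflat}) with part (b) for $R'$, applied on each coset $W'w$. Since $\|Z\|\le\frac12$ and $h$ is $W'$--invariant, (\ref{factor}) gives the two-sided estimate
\begin{equation}\label{twosided}
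\sum_w|E(x,w\l)|\asymp\sum_wh(w\l)\,|E'(x,w\l)|\asymp\sum_wh(w\l)\,m'(x,w\l)\asymp M(x,\l).
\end{equation}
In the curved case, part (a) for $R'$ together with (\ref{factor}), (\ref{bcurved}) and (\ref{exc}) gives
\[
\sum_{v\in W}\big|b(v\l)G'_{v\l}(x)\big|\lesssim\delta(x)M_0(x,\l),\qquad
\sum_{v\in W'\backslash W}\big|c''(v\l)F'_{v\l}(x)\big|\lesssim\delta(x)M(x,\l).
\]
Both bounds in (a) now follow from Thm.~\ref{descent}.

\medskip\noindent{\it Part (a) for all $\l$.} Put $\l_z=\l+z\eta_0/r$ for $z\in\C$. This point is separated unless $\im z$ lies in one of $|\mathcal L|$ intervals of length at most $2L$. Hence there are numbers $\theta_-<0<\theta_+$ with $|\theta_\pm|\le C$ such that $\l_z$ is separated on the two lines $\im z=\theta_\pm$. On these lines, by Lemma \ref{weights}(i),
\[
|F_{\l_z}(x)|\lesssim M(x,\l_z)\lesssim\e^{C|z|}M(x,\l).
\]
By (A) the function $\e^{-z^2}F_{\l_z}(x)$ tends to zero at both ends of the strip between the lines. The maximum principle gives $|F_\l(x)|\lesssim M(x,\l)$. The same argument applies to $G_{w\l}(x)$ and $M_0$.

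\medskip\noindent{\it Part (b).} Only the lower bound remains. Both sides are $W$--invariant in $\l$, so we may assume that $\re\l$ is dominant. Let $E_w=E(wx,\l)$. Along a path $\l(s)$, the eigenvalue equation in the variable $\l$ gives
\[
\frac{\d}{\d s}\sum_w|E_w|^2=2\sum_w\re\B{\dot\l}{wx}|E_w|^2-\sum_{\a>0}k_\a\re\frac{\a(\dot\l)}{\a(\l)}\sum_w|E_w-E_{s_\a w}|^2 .
\]
First move from $\l$ to $\l_1$ with velocity $\eta_0/r$. On this segment $\re(\a(\dot\l)/\a(\l))\ge0$, so the right-hand side is at most $C\sum|E_w|^2$. Then move from $\l_1$ to the separated point $\l_{1+i\theta_+}$ with velocity $i\eta_0/r$. On this segment $|\a(\l)|\ge1/r$ for all roots, so the same bound holds. Thus $\sum|E_w|^2$ grows by a bounded factor along the path. By (\ref{twosided}) and Lemma \ref{weights}(i),
\[
\sum_w|E(x,w\l)|\gtrsim\sum_w|E(x,w\l_{1+i\theta_+})|\gtrsim M(x,\l_{1+i\theta_+})\gtrsim M(x,\l).
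\]

\medskip\noindent{\it Part (c).} The upper bound follows from (a) and Lemma \ref{weights}(iii). In the flat case the lower bound follows from (b), because $E(x,w\l)>0$.

Consider the curved case. By (D) and Lemma \ref{weights}(i) we may replace $\l$ by $\l+A\eta_0/r$. So it suffices to prove $F_\l(x)\gtrsim M(x,\l)$ when $\a(\l)\ge A/r$ for all $\a>0$, where $A\geq 1$ is a constant to be chosen. Part (c) for $R'$, the two-sided form of (\ref{bcurved}) and Lemma \ref{weights}(iii) give
\begin{equation}\label{mainterm}
c''(\l)F'_\l(x)/\delta(x)\ge c_1M(x,\l),
\end{equation}
with $c_1>0$ independent of $A$. We treat large and bounded $r$ separately.

For large $r$ consider
\[
\Theta(z)=F_{\l_z}(x)-c''(\l_z)F'_{\l_z}(x)/\delta(x)
\]
on the rectangle $|\re z|\le c_2A$, $\theta_-\le\im z\le\theta_+$. We take $c_2$ so small that $\re\a(\l_z)\ge A/(2r)$ there for all $\a>0$, so $\Theta$ is holomorphic. On the vertical sides $|\Theta|\lesssim M(x,\l_z)$, by (a) and (\ref{bcurved}).

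On the horizontal sides we use (\ref{descF}). For $w\notin W'$, (\ref{neg}) provides $\a\in R''$ with $\re\a(w\l_z)\le-A/(2r)$, while $|\im\a(w\l_z)|\le C/r$. If $A$ is large, Lemma \ref{weights}(ii) gives $m(x,w\l_z)\lesssim\e^{-cA}M(x,\l_z)$. Together with (\ref{bcurved}) and (\ref{exc}), this bounds the contribution of the cosets other than $W'$, and we obtain
\[
|\Theta(z)|\lesssim(\e^{-cr}+\e^{-cA})\,M(x,\l_z).
\]
On the vertical sides $|\e^{-z^2}|\e^{C|z|}\lesssim\e^{-cA}$. So the maximum principle for $\e^{-z^2}\Theta(z)$ gives $|\Theta(0)|\lesssim(\e^{-cr}+\e^{-cA})M(x,\l)$. By (\ref{mainterm}) there are constants $r_0$ and $A_0$ such that $F_\l(x)\ge\frac12c_1M(x,\l)$ whenever $r\ge r_0$ and $A\ge A_0$.

Now let $r\le r_0$. By (\ref{neg}), $d_1-d_w\gtrsim A/r$ for $w\notin W'$. For large $A$ we can apply Lemma \ref{real} with $\Delta=cA/r$, and $\varepsilon(r)\lesssim1/A$ by (\ref{eps}). With Proposition \ref{limit} and part (a) this gives
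\[
G_{w\l}(x)=b(\l)G'_{w\l}(x)/\delta(x)+O(A^{-1/2})M(x,\l),\qquad w\in W'.
\]
Since $r\le r_0$, the numbers $\pi'(w\l)$ are bounded and $1\le\pi''(\l)\le C$. Multiply by $\pi'(w\l)$ and sum over $W'$. The positivity of $G_\l$ and formula (\ref{sym}) for $W'$ yield
\[
|W|F_\l(x)\ge\sum_{w\in W'}G_\l(wx)=\frac{|W|\,c''(\l)F'_\l(x)}{\pi''(\l)\,\delta(x)}+O(A^{-1/2})M(x,\l).
\]
By (\ref{mainterm}) the right-hand side is $\gtrsim M(x,\l)$ once $A\ge A_0$ is large enough. This completes the induction. \QED

We conclude with the correlation functions, which for complex $\mathfrak g$ are the integrals evaluated in \cite{BP}.

\begin{corollary}\label{corr}
Let $\mathfrak g=\mathfrak k+\mathfrak p$ be any real semisimple Lie algebra, and let $P$ be a polynomial on $\mathfrak p\times\mathfrak p_\C$ that is homogeneous of degrees $d_1$ and $d_2$ in its two arguments. For all $x\in\A$ and $\l\in\A_\C$,
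\[
\Big|\int_K\d U\,P(x,Ad_U\l)\,\e^{\B x{Ad_U\l}}\Big|\le C_P\,|x|^{d_1}|\l|^{d_2}\sum_{w\in W}\frac{\big|\e^{\B x{w\l}}\big|}{\prod_{\a\in R^0_+}\big(1+|\a(x)\a(w\l)|\big)^{n_\a}}\ .
\]
\end{corollary}
\pf We may assume $\l\ne0$. The integral equals $P(x,\partial_X)\psi(X)$ at $X=x$, where $\psi(X)=\int_K\d U\,\e^{\B X{Ad_U\l}}$ for $X\in\mathfrak p$. The function $\psi$ is an eigenfunction of the Laplacian of $\mathfrak p$ with eigenvalue $\B\l\l$. By interior elliptic estimates, its derivatives of order $d_2$ at $x$ are bounded by $C|\l|^{d_2}$ times the supremum of $|\psi|$ on the ball of radius $1/|\l|$ around $x$.

The map sending $X\in\mathfrak p$ to its $K$--conjugate in $\Ap$ is $1$--Lipschitz. The Weyl sum in the statement is $W$--invariant in $x$, and it changes by a bounded factor when $x$ moves by $1/|\l|$. Since $\psi$ is $K$--invariant, Thm.~\ref{main}(a) bounds the supremum by a constant times this sum. \QED

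\end{document}
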